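\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thrm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title[Continuum limits at optimal regularity]{Continuum limits of the Ablowitz--Ladik hierarchy\\ at optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ablowitz--Ladik system converges, in the continuum limit, to the cubic nonlinear Schr\"odinger equation and to the complex modified Korteweg--de Vries equation for all initial data in $H^s(\R)$ with $-\frac12<s\leq 0$. No frequency cutoff is imposed on the lattice data, and the lower bound on $s$ is optimal. The convergence theorem covers the whole Ablowitz--Ladik hierarchy, focusing and defocusing. As a consequence, every equation in the NLS hierarchy is globally well-posed in $H^s(\R)$ for all $s>-\frac12$.

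The proof uses no dispersive estimates. Microscopic conservation laws control the Weyl solutions away from the real axis, and a Phragm\'en--Lindel\"of argument for the transfer matrix in time identifies the limit.
\end{abstract}

\maketitle

\section{Introduction}

An integrable evolution on the line, or on a lattice, can usually be written as the compatibility condition for two linear problems that depend on a spectral parameter $\lambda$:
\begin{equation}\label{E:linear}
\p_x\psi=U\psi\quad(\text{or }\psi_{n+1}=U_n\psi_n)\qtq{and}\p_t\psi=V\psi .
\end{equation}
Compatibility provides a transfer matrix $G(\lambda)$ that carries $\psi$ from one point of spacetime to another. We will study the Ablowitz--Ladik system \eqref{AL}, the cubic nonlinear Schr\"odinger equation \eqref{NLS}, the complex modified Korteweg--de Vries equation \eqref{mKdV}, and the hierarchies to which they belong. For all of these, $G$ is an entire function of $\lambda$. Together with conservation laws, this fact turns out to determine how rough solutions evolve.

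Our starting point is the paper \cite{HGKV:lattice} of Harrop-Griffiths, Killip, and Vi\c san, which constructs coercive microscopic conservation laws for the Toda and Ablowitz--Ladik lattices. One of its stated aims is to prepare the way for continuum limits of very rough solutions. The natural benchmark is the theorem of the same authors \cite{HGKV} that \eqref{NLS} and \eqref{mKdV} are globally well-posed in $H^s(\R)$ for $s>-\frac12$. At and below the scaling-critical exponent $s=-\frac12$, norms can inflate instantaneously; see \cite{HGKV,Kishimoto,Oh}. This leads to the question addressed here: Does the lattice approximate the continuum throughout the range in which the continuum problem is well-posed?

Earlier answers require more regularity. Killip, Ouyang, Vi\c san, and Wu proved that \eqref{AL} converges to \eqref{NLS} for $L^2$ data \cite{KOVW1} and to \eqref{mKdV} for $H^1$ data \cite{KOVW2}, after a frequency cutoff is applied to the data. For the non-integrable discrete NLS, see \cite{HongYang}. In the parallel story for KdV, Koch and Liu recently treated the Toda lattice in $H^1$ \cite{KochLiu1} and then the Fermi--Pasta--Ulam chain for $s>-\frac34$ \cite{KochLiu2}.

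Below $L^2$, the cubic nonlinearity has no meaning at a fixed time. In \cite{HGKV} this is overcome by combining the method of commuting flows \cite{KV} with local smoothing estimates for a family of auxiliary evolutions. The difficulty grows with the order of the equation. For the KdV hierarchy, the program has been carried out in \cite{BKV,KKL}. For the higher equations of the NLS hierarchy, the best results known to us require positive regularity that grows with the order. For example, Adams \cite{Adams} proves well-posedness of the equation of order $2j$ for $s\geq\frac{j-1}2$; see also \cite{Grunrock} for the real mKdV hierarchy.

We answer the question affirmatively, for all flows at once. Theorem~\ref{T:AL} says that if the dispersion relations of a sequence of Ablowitz--Ladik flows converge to a polynomial, with a natural growth bound, and the data converge in $H^s$ for some $-\frac12<s\leq0$, then the solutions converge in $C_tH^s$. It also holds in the weak topology. This shows that wave packets with different carrier frequencies evolve independently (Corollary~\ref{C:packets}). The same argument gives Theorem~\ref{T:NLS}: every equation of the NLS hierarchy is globally well-posed in $H^s(\R)$ for all $s>-\frac12$. For \eqref{NLS} and \eqref{mKdV}, this is a new proof of the well-posedness theorem of \cite{HGKV}.

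We never estimate a nonlinearity, nor a current. Let $\Psi(t)$ be the matrix of Weyl solutions of the spatial problem in \eqref{E:linear}, evaluated at a fixed point. Conservation laws keep $\Psi(t)$ close to the identity for large $\lambda$ outside thin sectors around the real axis. There, the transfer matrix from time $0$ to time $t$ is given by
\[
G=\Psi(t)\,D\,\diag(e^{-it\omega(\lambda)},1)\,\Psi(0)^{-1},
\]
where $\omega$ is the dispersion relation and $D$ is diagonal and close to the identity. Inside the sectors, $G$ is controlled by the maximum principle. Thus $G$ survives the continuum limit as an entire function of finite order, even though $V$ need not. If two limits issue from the same data, then the exponentials cancel in the quotient of their transfer matrices. By the theorems of Phragm\'en--Lindel\"of and Liouville, this quotient is the identity, and so the two limits agree.

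Several ingredients have antecedents. Describing a flow through entire matrices acting on Weyl functions belongs to the theory of Sato and Segal--Wilson \cite{SW}; see in particular Kotani \cite{Kotani} and Remling \cite{Remling}. The entire solution of \eqref{E:linear} is also central to the work of Bilman and Miller \cite{BM}. Our uniqueness argument resembles Bennewitz's proof of the local Borg--Marchenko theorem \cite{Bennewitz}. The a priori bounds follow the scheme of \cite{KVZ}, using a pointwise non-negative version of the coercive density found in \cite[\S5]{HGKV:lattice}.

The method has limitations. We obtain no rate of convergence and no local smoothing. Rough solutions are understood as limits of smooth ones. We do not treat periodic or thermal data.

The plan is as follows. Sections~\ref{S:NLS} and~\ref{S:AL} introduce the continuum and lattice hierarchies and state the results. Section~\ref{S:Weyl} develops estimates that are uniform in the lattice spacing. Section~\ref{S:G} studies the transfer matrix and completes the proofs.

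\section{NLS \& mKdV}\label{S:NLS}

Throughout, $\mu=1$ in the defocusing case and $\mu=-1$ in the focusing case. Given a complex-valued function $q$, we write $r:=\mu\bar q$ and
\[
U(\lambda):=\begin{bmatrix} i\lambda & q\\ r&0\end{bmatrix}.
\]
There is a unique formal series $\Pi=\diag(1,0)+\sum_{j\geq1}\lambda^{-j}\Pi_j$ with $\Pi^2=\Pi$ and $\p_x\Pi=[U,\Pi]$. The entries of each $\Pi_j$ are polynomials in $q$, $r$, and their derivatives, with no constant term. Given a real polynomial $\omega$, let $V$ be the polynomial part of $-i\omega(\lambda)\Pi$. The NLS (or AKNS) hierarchy \cite{AKNS} consists of the equations
\begin{equation}\label{NLSw}\tag{NLS$_\omega$}
\p_tU=\p_xV+[V,U].
\end{equation}
Each has the form $i\p_tq=\omega(-i\p_x)q+(\text{nonlinear terms})$. The choices $\omega(\lambda)=\lambda^2$ and $\omega(\lambda)=-\lambda^3$ give
\begin{align}
i\p_tq&=-q''+2\mu|q|^2q,\label{NLS}\tag{NLS}\\
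\p_tq&=-q'''+6\mu|q|^2q'.\label{mKdV}\tag{mKdV}
\end{align}
By a \emph{classical solution} we mean one that is $C^1$ in time with values in $H^\infty(\R)$.

\begin{thrm}\label{T:NLS}
Fix $s>-\frac12$. There are maps $\Phi^\omega:H^s(\R)\to H^s(\R)$, indexed by real polynomials $\omega$ and independent of $s$, with the following properties:
\begin{enumerate}
\item[(i)] $\Phi^0$ is the identity and $\Phi^{\omega+\omega'}=\Phi^\omega\circ\Phi^{\omega'}$.
\item[(ii)] For each $\omega$, the map $(t,q)\mapsto\Phi^{t\omega}(q)$ is continuous from $\R\times H^s$ to $H^s$.
\item[(iii)] Every classical solution of \eqref{NLSw} satisfies $q(t)=\Phi^{t\omega}(q(0))$.
\end{enumerate}
\end{thrm}

Inverse scattering shows that, for each $\omega$, a dense set of Schwartz data generate global Schwartz solutions of \eqref{NLSw}, and that these conserve the transmission coefficient; see \cite{BC1,BC2,Zhou}. Thus $\Phi^{t\omega}$ is the unique continuous extension of the classical solution map. This is the notion of global well-posedness used in \cite{HGKV,KV}. Inverse scattering enters the proof of Theorem~\ref{T:NLS} only for $s>0$.

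\section{Ablowitz--Ladik}\label{S:AL}

With $\beta_n:=\mu\bar\alpha_n$, the Ablowitz--Ladik system \cite{AL} reads
\begin{equation}\label{AL}\tag{AL}
i\p_t\alpha_n=2\alpha_n-(1-\alpha_n\beta_n)(\alpha_{n+1}+\alpha_{n-1}).
\end{equation}
In the defocusing case one requires $|\alpha_n|<1$. We briefly recall the construction of its hierarchy; compare \cite[Chapter~3]{GHMT}. Let
\[
U_n(w):=\begin{bmatrix} w&\alpha_n\\ w\beta_n&1\end{bmatrix}\qtq{and}\Psi_n:=\begin{bmatrix}1&\ell_n\\ m_n&1\end{bmatrix}.
\]
The relation
\begin{equation}\label{E:diag}
U_n\Psi_n=\Psi_{n+1}\Lambda_n,\qquad \Lambda_n:=\diag\bigl(w+\alpha_nm_n,\ 1+w\beta_n\ell_n\bigr),
\end{equation}
amounts to the Riccati equations
\begin{equation}\label{E:Ric n}
m_{n+1}=\frac{w\beta_n+m_n}{w+\alpha_nm_n}\qtq{and}\ell_n=\frac{\ell_{n+1}-\alpha_n}{w(1-\beta_n\ell_{n+1})}.
\end{equation}
These can be solved by formal power series in $1/w$, starting with $m_n=\beta_{n-1}+\cdots$ and $\ell_n=-\alpha_n/w+\cdots$. Each coefficient is a polynomial in finitely many $\alpha_j,\beta_j$ with no constant term. The series $\Pi_n:=\Psi_n\diag(1,0)\Psi_n^{-1}$ then satisfies $\Pi_{n+1}U_n=U_n\Pi_n$.

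Given $a\in\C$ and $j\geq1$, write $-iaw^j\Pi_n=W_n+W_n'$, where $W_n$ retains the non-negative powers of $w$ in the first row and the positive powers in the second. Then
\[
X:=W_{n+1}U_n-U_nW_n=U_nW_n'-W'_{n+1}U_n .
\]
By the first expression, $X$ is a polynomial in $w$ and all entries but $X_{12}$ are divisible by $w$. By the second, $X_{21}=O(w)$ and the other entries are $O(1)$ as $w\to\infty$. So $X$ is off-diagonal, with $X_{12}$ and $X_{21}/w$ independent of $w$, just like $\p_tU_n$. Moreover,
\[
U_n(w)=wC\,\overline{U_n(1/\bar w)}\,C^{-1}\qtq{with}C=\begin{bmatrix}0&1\\ \mu&0\end{bmatrix}.
\]
Hence adding $C\,\overline{W_n(1/\bar w)}\,C^{-1}$ to $W_n$ makes the equation $\p_tU_n=X$ consistent with $\beta=\mu\bar\alpha$.

We now sum over $j$, add a constant diagonal matrix, and subtract a scalar. For each Laurent polynomial $\Omega(w)$ that is real on $|w|=1$, this yields an evolution
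\begin{equation}\label{ALw}\tag{AL$_\Omega$}
\p_tU_n=V_{n+1}U_n-U_nV_n .
\end{equation}
Here $V_n$ is a Laurent polynomial in $w$, its coefficients are polynomials in finitely many $\alpha_{n+j},\beta_{n+j}$, and $V_n=\diag(-i\Omega(w),0)$ when $\alpha\equiv0$. For example, $\Omega(w)=a_0+aw+\bar aw^{-1}$ gives
\begin{equation}\label{E:three}
i\p_t\alpha_n=a_0\alpha_n+(1-\alpha_n\beta_n)(a\alpha_{n+1}+\bar a\alpha_{n-1}).
\end{equation}
Each \eqref{ALw} is an ODE in $\ell^2(\Z)$ with a smooth vector field. Taking determinants gives $\p_t\log(1-\alpha_n\beta_n)=\tr V_{n+1}-\tr V_n$. Thus the mass
\begin{equation}\label{E:mass}
-\mu\sum_n\log(1-\mu|\alpha_n|^2)
\end{equation}
is conserved and solutions are global.

We turn to the continuum limit. Let the lattice spacing $h$ tend to zero along a sequence. For each $h$, choose a dispersion relation $\Omega_h$ and a frame velocity $c_h\in\R$, and set
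\[
\omega_h(\lambda):=\Omega_h(e^{ih\lambda})-c_h\lambda .
\]
We assume that for some constants $C$ and $N$,
\begin{equation}\label{H}
\omega_h\to\omega\ \text{on $\R$}\qtq{and}|\omega_h(\lambda)|\leq C(1+|\lambda|)^N\ \text{for complex $|\lambda|\leq\tfrac{2\pi}h$.}
\end{equation}
By Vitali's theorem, the convergence is locally uniform on $\C$ and $\omega$ is a real polynomial. Every real polynomial arises in this way: take $c_h=0$ and
\begin{equation}\label{E:standard}
\omega_h(\lambda)=\omega\bigl(\tfrac1h\sin(h\lambda)\bigr).
\end{equation}

For $f\in\ell^2$, let $I_hf$ be the $L^2$ function with Fourier support in $[-\frac\pi h,\frac\pi h]$ and $[I_hf](hn)=f_n$. We write $P_h$ for the Fourier projection onto this interval. Given an $\ell^2$ solution $\alpha^h$ of \eqref{ALw} with $\Omega=\Omega_h$, we define
\[
q^h(t,x):=\tfrac1h[I_h\alpha^h(t)](x+c_ht).
\]
If $q^h(0)$ is bounded in $H^s$ with $-\frac12<s\leq0$, then $\|\alpha^h(0)\|_{\ell^2}^2\lesssim h^{1+2s}$. The constraint $|\alpha_n|<1$ is therefore automatic for small $h$.

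\begin{thrm}\label{T:AL}
Fix $-\frac12<s\leq0$ and $q_0\in H^s(\R)$, and assume \eqref{H}.
\begin{enumerate}
\item[(a)] If $q^h(0)\to q_0$ in $H^s$, then for every $T>0$,
\[
\lim_{h\to0}\ \sup_{|t|\leq T}\bigl\|q^h(t)-\Phi^{t\omega}(q_0)\bigr\|_{H^s}=0 .
\]
\item[(b)] If $q^h(0)\to q_0$ weakly in $H^s$ and $t_h\to t$, then $q^h(t_h)\to\Phi^{t\omega}(q_0)$ weakly in $H^s$.
\end{enumerate}
\end{thrm}

Let us specialize to \eqref{AL}. Fix a carrier frequency $\theta$ and $d\in\{2,3\}$. If $\alpha(\tau)$ solves \eqref{AL}, then the envelope
\begin{equation}\label{E:envelope}
e^{-i\theta n+i(2-2\cos\theta)\tau}\alpha_n(\tau),\qquad \tau=h^{-d}t,
\end{equation}
solves \eqref{E:three} with $a_0=2h^{-d}\cos\theta$ and $a=-h^{-d}e^{i\theta}$. Choosing $c_h=2h^{1-d}\sin\theta$, we get
\[
\omega_h(\lambda)=2h^{-d}\bigl[(1-\cos h\lambda)\cos\theta+(\sin h\lambda-h\lambda)\sin\theta\bigr].
\]
Thus \eqref{H} holds in the following two cases:
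\begin{equation}\label{E:cases}
d=2,\ \ \omega=\lambda^2\cos\theta;\qquad\text{or}\qquad d=3,\ \ \theta=\pm\tfrac\pi2,\ \ \omega=\mp\tfrac13\lambda^3 .
\end{equation}
Up to a constant factor in time, the limits are \eqref{NLS} and \eqref{mKdV}, respectively.

For these two equations, part (a) is false when $s\leq-\frac12$, even for $q_0=0$. Indeed, by \cite[Appendix~A]{HGKV} there are Schwartz solutions $q_j$ and times $t_j\to0$ with $\|q_j(0)\|_{H^s}\to0$ and $\|q_j(t_j)\|_{H^s}\to\infty$. Using (a) in $L^2$, we may approximate $q_j$ on $[-1,1]$ to within $1/j$ by a lattice solution with spacing $h_j<1/j$. These lattice solutions form a counterexample.

Part (b) requires nothing of the data away from the carrier frequency beyond boundedness. This yields a superposition principle.

\begin{cor}\label{C:packets}
Fix $d$ and let $\theta_1,\dots,\theta_J$ be distinct modulo $2\pi$, with corresponding $\omega_j$ as in \eqref{E:cases}. Given $\phi_j\in L^2(\R)$, let $q_j(t)=\Phi^{t\omega_j}(\phi_j)$ and
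\[
A^h_n(\tau):=h\sum_{j=1}^Je^{i\theta_jn-i(2-2\cos\theta_j)\tau}\,[P_hq_j]\bigl(h^d\tau,\ h(n-2\tau\sin\theta_j)\bigr).
\]
If $\alpha^h$ solves \eqref{AL} and $\|\alpha^h(0)-A^h(0)\|_{\ell^2}=o(h^{1/2})$, then for every $T>0$,
\[
\sup_{|\tau|\leq Th^{-d}}\|\alpha^h(\tau)-A^h(\tau)\|_{\ell^2}=o(h^{1/2}).
\]
\end{cor}

The proofs of these results appear at the end of Section~\ref{S:G}.

\section{Weyl functions}\label{S:Weyl}

In this section we fix $-\frac12<s<0$ and put $\nu:=s+\frac12$. All constants are independent of $h$.

For $h>0$, a \emph{lattice function} is an $L^2$ function $f$ with Fourier support in $[-\frac\pi h,\frac\pi h]$. We identify it with its samples $f_n=f(hn)$, so that $\int fg\,dx=h\sum f_ng_n$. Products of lattice functions are always formed sample by sample. We write
\[
Sf:=f(\cdot+h),\qquad w:=e^{ih\lambda},\qquad \alpha_n=hq_n,\qquad \beta_n=hr_n .
\]
We also allow $h=0$, which refers to functions on the line with their usual product.

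For $k\geq1$, define
\[
\|f\|_{\sigma,k}^2:=\int(k^2+\xi^2)^\sigma|\hat f(\xi)|^2\,d\xi\qtq{and}\eta(q,k):=k^{-\nu}\|q\|_{s,k}\leq k^{-\nu}\|q\|_{H^s}.
\]
We will use the following estimates:
\begin{align}
\|f\|_{L^\infty}\lesssim\|\hat f\|_{L^1}&\lesssim k^{-\nu}\|f\|_{s+1,k},\label{E:Sob}\\
\|fg\|_{\sigma,k}&\lesssim k^{-\nu}\|f\|_{s+1,k}\|g\|_{\sigma,k}\qtq{for}|\sigma|\leq s+1,\label{E:prod}\\
\|\mathbf 1_{(-\infty,x)}f\|_{-s,k}&\lesssim\|f\|_{-s,k}.\label{E:cut}
\end{align}
The first is Cauchy--Schwarz. A product corresponds to convolution on $\R/\frac{2\pi}h\Z$, and the distance to the origin in this group is subadditive. So \eqref{E:prod} with $\sigma=s+1$ follows from \eqref{E:Sob} and Young's inequality. The other cases follow by duality and interpolation. On the Fourier side, \eqref{E:cut} is the boundedness of the Riesz projection with the weight $(k^2+\xi^2)^{-s}$. This holds by \cite{HMW}, because the $A_2$ constant of the weight is bounded uniformly in $k$ and $h$ when $|s|<\frac12$.

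The equations \eqref{E:Ric n} can be rewritten as
\begin{equation}\label{E:Ric}
Mm=wr-q\,m\,Sm\qtq{and}M'\ell=q-wr\,\ell\,S\ell,
\end{equation}
where $M:=\frac1h(wS-1)$ and $M':=\frac1h(S-w)$. When $h=0$, we take $M:=\p_x+i\lambda$ and $M':=\p_x-i\lambda$. In that case, \eqref{E:Ric} says that
\[
U\Psi=\p_x\Psi+\Psi\Lambda\qtq{with}\Psi=\begin{bmatrix}1&\ell\\ m&1\end{bmatrix},\quad\Lambda:=\diag(i\lambda+qm,\ r\ell).
\]

Given $0<\delta\leq1$, we call $\lambda$ \emph{$\delta$-admissible} for $q$ if
\[
|\Im\lambda|\geq\delta|\lambda|,\quad |\lambda|\geq1,\quad h|\Re\lambda|\leq\pi,\quad h|\lambda|\leq2\pi,\qtq{and}\eta(q,|\lambda|)\leq\eps,
\]
where $\eps=\eps(s,\delta)$ is a small constant. We define diagonal matrices
\[
\rho_n:=\diag\bigl(\log[1+w^{-1}\alpha_nm_n],\ \log[1+w\beta_n\ell_n]\bigr)\qtq{and}Z_n:=\exp\sum_{j<n}\rho_j .
\]
When $h=0$, we set $Z(x):=\exp\int_{-\infty}^x\diag(qm,r\ell)\,dy$.

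\begin{lem}\label{L:Weyl}
Suppose $\lambda$ is $\delta$-admissible, and write $k=|\lambda|$ and $\eta=\eta(q,k)$. Then \eqref{E:Ric} has unique solutions $m,\ell$ in the ball $\{\|f\|_{s+1,k}\leq k^\nu\}$. They depend smoothly on $q$. With constants depending only on $s$ and $\delta$,
\begin{gather}
\|m\|_{s+1,k}+\|\ell\|_{s+1,k}\lesssim\|q\|_{s,k},\qquad\|m-wM^{-1}r\|_{s+1,k}\lesssim\eta^2\|q\|_{s,k},\label{E:m}\\
\sup\|\Psi-I\|\lesssim\eta,\qquad\sup\|Z-I\|\lesssim\eta^2.\label{E:PsiZ}
\end{gather}
Moreover, $q$ is determined by $m$.
\end{lem}

\begin{proof}
For $h>0$ we have $|w|\approx1$. The symbols of $M$ and $M'$ have size
\[
|\Im\lambda|+\dist\bigl(\xi\pm\Re\lambda,\tfrac{2\pi}h\Z\bigr)\approx k+|\xi|\qtq{for}|\xi|\leq\tfrac\pi h .
\]
The same holds for $h=0$. By \eqref{E:prod}, the map $m\mapsto M^{-1}(wr-q\,m\,Sm)$ sends the ball into the ball of radius $O(\|q\|_{s,k})$, with Lipschitz constant $O(\eta)$. The same is true for $\ell$. This gives existence, uniqueness, smooth dependence, and \eqref{E:m}. The bound on $\Psi$ then follows from \eqref{E:Sob}.

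Using \eqref{E:cut}, we have
\[
\Bigl|\sum_{j<n}\alpha_jm_j\Bigr|\lesssim\|q\|_{s,k}\|m\|_{-s,k}\leq k^{-2\nu}\|q\|_{s,k}\|m\|_{s+1,k}\lesssim\eta^2,
\]
and likewise for $\int_{-\infty}^xqm$ when $h=0$. As $hk\lesssim1$, we also have
\[
\sum_j|\alpha_jm_j|^2\lesssim\eta^2h\|q\|_{L^2}^2\lesssim\eta^2h^{1+2s}\|q\|_{s,k}^2\lesssim\eta^4 .
\]
These bounds and their analogues for $\beta_j\ell_j$ give the estimate on $Z$.

Finally, if two potentials share the same $m$, then their difference $u$ satisfies $w\mu\bar u=u\,m\,Sm$. So $\|u\|_{s,k}\lesssim\eta^2\|u\|_{s,k}$, and $u=0$.
\end{proof}

As $m$ and $\ell$ are obtained by iteration starting from zero, they do not depend on $s$ or $\delta$. Our next lemma contains the microscopic conservation law, in its classical Jost-solution form. All we need to know about the current is its limit at infinity.

\begin{lem}\label{L:micro}
Let $\alpha=hq$ be an $\ell^2$ solution of \eqref{ALw}, and suppose that $\lambda$ is $\delta$-admissible throughout a time interval. On this interval, $\sum_n\rho_n$ is conserved and
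\[
Y_n(t):=\Psi_n(t)Z_n(t)\diag\bigl(w^ne^{-it\Omega(w)},1\bigr)
\]
satisfies $Y_{n+1}=U_nY_n$ and $\p_tY_n=V_nY_n$.

Similarly, for a classical solution of \eqref{NLSw}, the matrix $\Psi Z\diag(e^{i\lambda x-it\omega(\lambda)},1)$ solves both equations in \eqref{E:linear}.
\end{lem}

\begin{proof}
The spatial equation is \eqref{E:diag}. By Lemma~\ref{L:Weyl}, the sequences $m$ and $\ell$ are $C^1$ in time with values in $\ell^2$. Thus $\rho$ is $C^1$ with values in $\ell^1$, and
\[
R_n:=\Psi_n^{-1}(V_n\Psi_n-\p_t\Psi_n)\longrightarrow R_\infty:=\diag(-i\Omega(w),0)\qtq{as}n\to\pm\infty .
\]
From \eqref{E:diag} and \eqref{ALw}, we get $\p_t\Lambda_n=R_{n+1}\Lambda_n-\Lambda_nR_n$. So in passing from $n$ to $n+1$, each off-diagonal entry of $R_n$ is multiplied by a non-zero factor that tends to $w^{\pm1}$ as $|n|\to\infty$. Since $|w|\neq1$ and $R_n$ is bounded, these entries vanish. The diagonal entries give
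\begin{equation}\label{E:micro}
\p_t\rho_n=R_{n+1}-R_n .
\end{equation}
Summing, we find that $\sum\rho_n$ is conserved and that $Z_n^{-1}\p_tZ_n=R_n-R_\infty$. Together with $\p_t\Psi_n=V_n\Psi_n-\Psi_nR_n$, this gives $\p_tY_n=V_nY_n$.

In the continuum, $R:=\Psi^{-1}(V\Psi-\p_t\Psi)$ tends to $\diag(-i\omega(\lambda),0)$ as $x\to\pm\infty$ and satisfies $\p_t\Lambda=\p_xR+[R,\Lambda]$. Its off-diagonal entries are bounded solutions of $f'=\pm(i\lambda+qm-r\ell)f$. As $\Im\lambda\neq0$ and $qm-r\ell\in L^1$, they vanish. We conclude as before.
\end{proof}

We now specialize to $\lambda=-i\kappa$ with $\kappa\geq1$, so that $w=e^{h\kappa}$. When this $\lambda$ is $1$-admissible, we define
\begin{equation}\label{E:E}
E_\kappa(q):=\sum_n\int_{w^{-2}}^1\frac{|m_n|^2\,d\tau}{1-\mu\tau|m_n|^2}\qquad\text{or}\qquad E_\kappa(q):=\int\frac{2\kappa|m|^2\,dx}{1-\mu|m|^2},
\end{equation}
according to whether $h>0$ or $h=0$. We take $\eps$ small enough that $|m|\leq\frac12$. The density is then non-negative, and $E_\kappa\approx\kappa\|m\|_{L^2}^2$.

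\begin{lem}\label{L:apriori}
Let $\alpha=hq$ be an $\ell^2$ solution of \eqref{ALw}. Then $E_\kappa$ is conserved for as long as $-i\kappa$ is $1$-admissible. Moreover, there is $\eps_0=\eps_0(s)>0$ so that if $1\leq k\leq\frac1h$ and $\eta(q(0),k)\leq\eps_0$, then
\begin{equation}\label{E:apriori}
\sup_{t\in\R}\|q(t)\|_{s,k}\lesssim\|q(0)\|_{s,k}.
\end{equation}
The implicit constant depends only on $s$.
\end{lem}

\begin{proof}
From \eqref{E:Ric n} and $\beta_n=\mu\bar\alpha_n$, we obtain
\[
|1+w^{-1}\alpha_nm_n|^2\bigl(1-\mu|m_{n+1}|^2\bigr)=(1-\alpha_n\beta_n)\bigl(1-\mu w^{-2}|m_n|^2\bigr).
\]
Taking logarithms and summing gives
\[
E_\kappa=\mu\sum_n\Bigl[2\log|1+w^{-1}\alpha_nm_n|-\log(1-\alpha_n\beta_n)\Bigr].
\]
This is conserved by Lemma~\ref{L:micro} and \eqref{E:mass}.

Suppose that $\eta:=\eta(q,k)$ is small, and let $\kappa$ range over the numbers $2^jk\leq\frac1h$ with $j\geq0$. All these are admissible, because $\eta(q,\kappa)\leq(k/\kappa)^\nu\eta$. As $-1<s<0$, for $|\xi|\leq\frac\pi h$ we have
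\[
\sum_\kappa\frac{\kappa^{2s+2}}{\kappa^2+\xi^2}\approx(k^2+\xi^2)^s,\qtq{and so}\sum_\kappa\kappa^{2s+2}\|wM^{-1}r\|_{L^2}^2\approx\|q\|_{s,k}^2 .
\]
On the other hand, \eqref{E:m} gives
\[
\sum_\kappa\kappa^{2s+2}\|m-wM^{-1}r\|_{L^2}^2\lesssim\sum_\kappa\eta(q,\kappa)^4\|q\|_{s,\kappa}^2\lesssim\eta^4\|q\|_{s,k}^2 .
\]
Thus $\sum_\kappa\kappa^{2s+1}E_\kappa(q)\approx\|q\|_{s,k}^2$ whenever $\eta$ is small. The left-hand side is conserved and $q(t)$ is continuous in time, so \eqref{E:apriori} follows by a continuity argument.
\end{proof}

In particular, if $q^h(0)$ is bounded in $H^s$, then fixing one large $k$ in \eqref{E:apriori} yields
\begin{equation}\label{E:bounded}
\limsup_{h\to0}\ \sup_{t\in\R}\|q^h(t)\|_{H^s}<\infty .
\end{equation}

The last lemma of this section treats the limit $h\to0$ at a fixed time. To accommodate the moving frame, we allow the lattice to be any translate $h\Z-y_h$. None of the preceding estimates is affected by this.

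\begin{lem}\label{L:limit}
Let $h\to0$, and let $q^h$ be lattice functions that converge weakly in $H^s$ to $q$. Fix $\lambda$ that is $\delta$-admissible for all of them. Then the corresponding $m^h$ and $\ell^h$ converge locally uniformly to the continuum functions $m$ and $\ell$ associated to $q$. For $\lambda=-i\kappa$, we also have:
\begin{enumerate}
\item[(i)] $E_\kappa(q)\leq\liminf E_\kappa(q^h)$.
\item[(ii)] If $q^h\to q$ in $H^s$, then $E_\kappa(q^h)\to E_\kappa(q)$.
\item[(iii)] If $E_\kappa(q^h)\to E_\kappa(q)$, then $q^h\to q$ in $H^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
We begin with an observation about lattice functions $f^h$ that are bounded in $H^{s+1}$. They are equicontinuous, since $s+1>\frac12$. Hence they converge weakly if and only if their samples converge locally uniformly. In that case, they converge in $L^2$ if and only if they are \emph{tight}, meaning that the contribution of the sites with $|x|>L$ to $h\sum|f^h_n|^2$ tends to zero as $L\to\infty$, uniformly in $h$. By interpolation, they then converge in $H^{-s}$ as well.

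Pass to a subsequence along which $m^h$ converges weakly in $H^{s+1}$, say to $\tilde m$. We pair \eqref{E:Ric} with the samples of $\varphi\in C_c^\infty$. By \eqref{E:prod} and the observation above, the lattice product $\varphi\,m^hSm^h$ converges to $\varphi\tilde m^2$ in $H^{-s}$. So the nonlinear term passes to the limit. The linear terms do too, after summation by parts. Thus $\tilde m$ solves the continuum equation and lies in the ball of Lemma~\ref{L:Weyl}, whence $\tilde m=m$. The argument for $\ell$ is identical.

Claim (i) now follows from \eqref{E:E} and Fatou's lemma. As the density in \eqref{E:E} is comparable to $\kappa|m^h|^2$, we also see that
\begin{equation}\label{E:Scheffe}
E_\kappa(q^h)\to E_\kappa(q)\iff m^h\text{ is tight}\iff m^h\to m\text{ in }L^2 .
\end{equation}

Next, we claim that $F^h:=M^{-1}(q^hm^hSm^h)$ is precompact in $L^2$ under the hypothesis of either (ii) or (iii). It suffices to show that $\int F^hg^h\to0$ for any lattice functions $g^h$ tending weakly to zero in $L^2$. Writing $M^T$ for the transpose of $M$, we have
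\[
\int F^hg^h\,dx=\int q^hf^h\,dx\qtq{with}f^h:=m^h\,Sm^h\,(M^T)^{-1}g^h .
\]
The last factor tends weakly to zero in $H^1$, and so $f^h$ tends weakly to zero in $H^{s+1}$. In case (ii), the integral tends to zero because $q^h$ converges strongly in $H^s$. In case (iii), $m^h$ is tight by \eqref{E:Scheffe}, and hence so is $f^h$. Then $f^h\to0$ in $H^{-s}$, and again the integral tends to zero.

Finally, $m^h=wM^{-1}r^h-F^h$. The symbol of $M$ is comparable to $\kappa+|\xi|$ and converges pointwise. Thus, in either case, $m^h$ converges in $L^2$ if and only if $q^h$ converges in $H^{-1}$. Together with \eqref{E:Scheffe}, this proves (ii) and (iii).
\end{proof}

\section{Transfer matrices}\label{S:G}

We say that $\lambda\to\infty$ \emph{nontangentially} if it does so within a region $|\Im\lambda|\geq\delta|\lambda|$, where $\delta>0$ is arbitrary. Let $q\in H^s(\R)$ for some $s>-\frac12$. By Lemma~\ref{L:Weyl}, the continuum matrix $\Psi(x,\lambda;q)$ is defined for large $\lambda$ in each such region, and it tends to $I$ nontangentially.

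Given two such potentials and a real polynomial $\omega$, we write
\[
q\xrightarrow{\ \omega\ }q'
\]
if the following holds for every $x\in\R$. There is an invertible matrix $G(\lambda)$, with $G$ and $G^{-1}$ entire and of finite order, such that
\begin{equation}\label{E:relation}
G(\lambda)\,\Psi(x,\lambda;q)=\Psi(x,\lambda;q')\,D(\lambda)\,\diag\bigl(e^{-i\omega(\lambda)},1\bigr),
\end{equation}
where $D(\lambda)$ is diagonal and tends to $I$ nontangentially. The identity is required only for sufficiently large $\lambda$ in each of the regions above.

\begin{lem}\label{L:rigid}
If $q\xrightarrow{\omega}q'$ and $q'\xrightarrow{\omega'}q''$, then $q'\xrightarrow{-\omega}q$ and $q\xrightarrow{\omega+\omega'}q''$. Moreover, given $q$ and $\omega$, there is at most one $q'$ with $q\xrightarrow{\omega}q'$.
\end{lem}

\begin{proof}
As diagonal matrices commute, the first two claims follow by inverting and multiplying the matrices $G$. For the last claim, it is then enough to show that $q\xrightarrow{0}q'$ implies $q=q'$.

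In this case, \eqref{E:relation} shows that $G\to I$ nontangentially. Let $N\geq1$ exceed the order of $G$. Consider two sectors of opening $1/N$, centered on the positive and negative real axes. Outside these sectors and on their boundaries, $G$ is bounded. By the Phragm\'en--Lindel\"of theorem, it is bounded inside them too. Liouville's theorem now gives $G\equiv I$. As $\Psi$ has ones on its diagonal, \eqref{E:relation} then forces $D=I$ and $\Psi(x,\lambda;q)=\Psi(x,\lambda;q')$. Thus $q$ and $q'$ have the same $m$ at every $x$, and Lemma~\ref{L:Weyl} gives $q=q'$.
\end{proof}

We come to the key step: this relation is inherited by weak limits of lattice solutions.

\begin{prop}\label{P:transfer}
Fix $-\frac12<s<0$ and assume \eqref{H}. Suppose that $t_h\to t$, and that $q^h(0)\to q$ and $q^h(t_h)\to q'$ weakly in $H^s$. Then $q\xrightarrow{t\omega}q'$.
\end{prop}

\begin{proof}
Fix $x$, and let $n=\lfloor x/h\rfloor$ and $n'=\lfloor(x+c_ht_h)/h\rfloor$. Let $G^h(\lambda)$ be the transfer matrix from site $n$ at time $0$ to site $n'$ at time $t_h$. It is obtained by solving $\p_tG=V_nG$ with $G(0)=I$ and then multiplying by finitely many $U_j^{\pm1}$ at time $t_h$. Both $G^h$ and its inverse are holomorphic functions of $w\in\C\setminus\{0\}$. As functions of $\lambda$, they are therefore entire and $\frac{2\pi}h$-periodic.

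By \eqref{E:bounded}, for each $\delta$ there is $A_\delta\geq1$ so that, for small $h$, the condition $\eta(q^h,|\lambda|)\leq\eps(s,\delta)$ holds at all times whenever $|\lambda|\geq A_\delta$. For $\delta$-admissible $\lambda$ with $|\lambda|\geq A_\delta$, Lemma~\ref{L:micro} gives
\begin{equation}\label{E:Gh}
G^h(\lambda)\Psi_n(0)=\Psi_{n'}(t_h)\,D^h\,\diag\bigl(e^{-it_h\omega_h(\lambda)+i\lambda b_h},1\bigr).
\end{equation}
Here $b_h:=h(n'-n)-c_ht_h$ satisfies $|b_h|\leq h$, and $D^h:=Z_{n'}(t_h)Z_n(0)^{-1}$. By \eqref{E:PsiZ},
\begin{equation}\label{E:Dh}
\|D^h-I\|\lesssim_\delta|\lambda|^{-2\nu}.
\end{equation}
Combining \eqref{E:Gh} with \eqref{H} and \eqref{E:PsiZ}, we find that for these $\lambda$,
\begin{equation}\label{E:order}
\|G^h(\lambda)^{\pm1}\|\leq C\exp\bigl(C|\lambda|^N\bigr),
\end{equation}
with $C$ independent of $h$. Increasing $N$, we may assume that it is even and positive.

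We now extend \eqref{E:order} across the real axis. Let $\delta=\frac1{4N}$, $A=A_{\delta/2}$, and
\[
B_h:=\bigl\{\lambda:\ |\Re\lambda|\leq\tfrac\pi h,\ \ |\Im\lambda|\leq A+\delta|\Re\lambda|\bigr\}.
\]
For small $h$, the top and bottom edges of $B_h$ consist of $\frac\delta2$-admissible points, so \eqref{E:order} holds on them. Consider $\zeta(\lambda):=\frac2h\sin(\frac{h\lambda}2)$. The function $\zeta^N$ is entire and $\frac{2\pi}h$-periodic, and $|\zeta|\lesssim|\lambda|$ on $B_h$. If $\lambda=u+iv$ lies on one of the two edges and $|u|\geq A/\delta$, then
\[
|\Re\zeta|\geq\tfrac2\pi|u|\qtq{and}\frac{|\Im\zeta|}{|\Re\zeta|}=\bigl|\cot(\tfrac{hu}2)\tanh(\tfrac{hv}2)\bigr|\leq\frac{|v|}{|u|}\leq2\delta .
\]
At such points $|\arg\zeta^N|\leq\frac12$. Consequently, $\Re\zeta^N\geq c|\lambda|^N-C$ along the whole of both edges. For $K$ large, the matrices $e^{-K\zeta^N}(G^h)^{\pm1}$ are thus bounded on the two edges, uniformly in $h$. Modulo $\frac{2\pi}h$, the region $B_h$ is a compact annulus whose boundary consists of these edges. By the maximum principle, \eqref{E:order} holds throughout $B_h$, with a larger $C$ that is still independent of $h$.

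We have now proved \eqref{E:order} for all $|\lambda|\leq\frac\pi h$. By Montel's theorem, along a subsequence, $G^h$ and its inverse converge locally uniformly to entire functions $G$ and $G^{-1}$ of finite order.

Finally, fix any $\delta>0$ and any $\lambda$ with $|\Im\lambda|\geq\delta|\lambda|$ and $|\lambda|\geq A_\delta$. In the moving frame, both sites $n$ and $n'$ lie within $h$ of $x$. So Lemma~\ref{L:limit} gives $\Psi_n(0)\to\Psi(x,\lambda;q)$ and $\Psi_{n'}(t_h)\to\Psi(x,\lambda;q')$. By \eqref{E:Gh}, $D^h$ converges to a diagonal matrix $D$, and \eqref{E:relation} holds with $t\omega$ in place of $\omega$. By \eqref{E:Dh}, $D\to I$ nontangentially.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:NLS} and~\ref{T:AL}]
We take $-\frac12<s<0$ in the first three steps.

\emph{Step 1: The flow and weak convergence.} Given $q_0\in H^s$ and $\omega$, consider the lattice flows \eqref{E:standard} with data $q^h(0)=P_hq_0$. We call this the \emph{standard approximation}. By \eqref{E:bounded}, $q^h(1)$ has a weak limit point $q'\in H^s$, and Proposition~\ref{P:transfer} gives $q_0\xrightarrow{\omega}q'$. We define $\Phi^\omega(q_0):=q'$. By Lemma~\ref{L:rigid}, this is unambiguous and independent of $s$, and Theorem~\ref{T:NLS}(i) holds.

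For any sequence as in Theorem~\ref{T:AL}(b), the functions $q^h(t_h)$ are bounded in $H^s$. By Proposition~\ref{P:transfer}, their only weak limit point is $\Phi^{t\omega}(q_0)$. This proves (b).

For a classical solution of \eqref{NLSw}, let $G$ solve $\p_tG=V(t,x)G$ with $G(0)=I$. As $V$ is a polynomial in $\lambda$, Gronwall's inequality shows that $G^{\pm1}$ are entire and of finite order. Lemma~\ref{L:micro} and \eqref{E:PsiZ} then give $q(0)\xrightarrow{t\omega}q(t)$. This proves Theorem~\ref{T:NLS}(iii).

\emph{Step 2: Conservation in the limit.} We apply Lemmas~\ref{L:apriori} and~\ref{L:limit} to the standard approximation. For all large $\kappa$, they give
\[
E_\kappa(\Phi^\omega(q_0))\leq\liminf E_\kappa(q^h(1))=\lim E_\kappa(q^h(0))=E_\kappa(q_0).
\]
Applying this to $-\omega$ and $\Phi^\omega(q_0)$ gives the reverse inequality. Thus
\begin{equation}\label{E:cons}
E_\kappa(\Phi^\omega(q_0))=E_\kappa(q_0)\quad\text{for all large $\kappa$.}
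\end{equation}

\emph{Step 3: Strong convergence.} We claim that under \eqref{H},
\begin{equation}\label{E:seq}
q^h(0)\to q_0\text{ in }H^s\ \text{ and }\ t_h\to t\quad\Longrightarrow\quad q^h(t_h)\to\Phi^{t\omega}(q_0)\text{ in }H^s.
\end{equation}
Weak convergence is already known. By Lemma~\ref{L:apriori}, Lemma~\ref{L:limit}(ii), and \eqref{E:cons},
\[
E_\kappa(q^h(t_h))=E_\kappa(q^h(0))\to E_\kappa(q_0)=E_\kappa(\Phi^{t\omega}(q_0))
\]
for large $\kappa$. So Lemma~\ref{L:limit}(iii) gives convergence in $H^{-1}$. The part of $q^h(t_h)$ at frequencies $|\xi|\geq k$ has $H^s$ norm $\lesssim\|q^h(t_h)\|_{s,k}$. By \eqref{E:apriori},
\[
\limsup_{h\to0}\|q^h(t_h)\|_{s,k}\lesssim\|q_0\|_{s,k}\to0\qtq{as}k\to\infty .
\]
This upgrades the convergence to $H^s$.

\emph{Step 4: The case $s=0$.} If $q^h(0)$ is bounded in $L^2$, then conservation of \eqref{E:mass} gives
\begin{equation}\label{E:L2}
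\|q^h(t)\|_{L^2}^2=(1+O(h))\|q^h(0)\|_{L^2}^2,
\end{equation}
uniformly in $t$. Thus (b) for $s=0$ follows from (b) for $s=-\frac14$. The standard approximation then shows that $\|\Phi^\omega(q_0)\|_{L^2}\leq\|q_0\|_{L^2}$. Reversing the flow, we see that equality holds. Weak convergence and convergence of norms now give \eqref{E:seq} for $s=0$.

\emph{Step 5: Continuity and uniformity.} Let $-\frac12<s\leq0$, and suppose that $q_j\to q_0$ in $H^s$ and $t_j\to t$. By \eqref{E:seq}, we may choose a decreasing sequence $h_j\to0$ so that the standard approximation with data $P_{h_j}q_j$ lies within $1/j$ of $\Phi^{t_j\omega}(q_j)$ at time $t_j$. As $P_{h_j}q_j\to q_0$, a second application of \eqref{E:seq} gives $\Phi^{t_j\omega}(q_j)\to\Phi^{t\omega}(q_0)$. This proves Theorem~\ref{T:NLS}(ii) in this range. Theorem~\ref{T:AL}(a) follows from this continuity, the compactness of $[-T,T]$, and \eqref{E:seq} applied along subsequences.

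\emph{Step 6: Theorem~\ref{T:NLS} for $s>0$.} We use the energies of Koch and Tataru \cite{KT}. They construct a real-analytic function $H_s$ on a neighborhood of the origin in $H^s$ such that
\[
H_s(q)=\|q\|_{H^s}^2+O(\|q\|_{H^s}^4),
\]
and whose value at a Schwartz function depends only on its transmission coefficient. On a small closed ball $\mathcal B$ about the origin, $H_s$ is therefore uniformly convex and comparable to $\|q\|_{H^s}^2$. Consequently, if $u_j\to u$ weakly in $\mathcal B$, then $H_s(u)\leq\liminf H_s(u_j)$. If in addition $H_s(u_j)\to H_s(u)$, then $u_j\to u$ strongly.

Let $q$ be small in $H^s$, and approximate it by data of global Schwartz solutions, as described after Theorem~\ref{T:NLS}. These solutions conserve $H_s$ and so remain in $\mathcal B$. By Step~5, they converge in $L^2$ at each time. Hence $\Phi^{t\omega}(q)\in\mathcal B$ and $H_s(\Phi^{t\omega}(q))\leq H_s(q)$. In particular, $\Phi^{t\omega}(q)$ is also small, and reversing the flow gives equality.

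Now suppose that $(t_j,q_j)\to(t,q)$ in $\R\times H^s$. Then $\Phi^{t_j\omega}(q_j)\to\Phi^{t\omega}(q)$ in $L^2$, and thus weakly in $H^s$. The values of $H_s$ converge too, so the convergence is strong.

Large data reduce to small data by the scaling $q\mapsto aq(a\,\cdot)$ with $a\ll1$. By \eqref{E:relation}, this scaling conjugates $\Phi^\omega$ to $\Phi^{\omega(\cdot/a)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:packets}]
Let $A^{h,j}$ denote the $j$th summand of $A^h$. The set $\{q_j(t):|t|\leq T\}$ is compact in $L^2$, so the Fourier transform of $A^{h,j}$ concentrates at $\theta_j$ as $h\to0$. Moreover, $\|q_j(t)\|_{L^2}=\|\phi_j\|_{L^2}$ by Step~4. Thus, uniformly for $|\tau|\leq Th^{-d}$,
\[
h^{-1}\langle A^{h,i}(\tau),A^{h,j}(\tau)\rangle_{\ell^2}\to\delta_{ij}\|\phi_j\|_{L^2}^2 .
\]
For the same reason, the function $q^{h,j}$ built from the envelope \eqref{E:envelope} of $\alpha^h$ at $\theta_j$ satisfies $q^{h,j}(0)\to\phi_j$ weakly in $L^2$. If $t_h=h^d\tau_h$ converges, then Theorem~\ref{T:AL}(b) gives
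\[
h^{-1}\langle\alpha^h(\tau_h),A^{h,j}(\tau_h)\rangle_{\ell^2}=\langle q^{h,j}(t_h),q_j(t_h)\rangle_{L^2}\to\|\phi_j\|_{L^2}^2 .
\]
Lastly, \eqref{E:L2} shows that $h^{-1}\|\alpha^h(\tau_h)\|_{\ell^2}^2\to\sum_j\|\phi_j\|_{L^2}^2$. Expanding the square, we deduce that $h^{-1}\|\alpha^h(\tau_h)-A^h(\tau_h)\|_{\ell^2}^2\to0$. As this holds along every subsequence and for every convergent $t_h\in[-T,T]$, the convergence is uniform.
\end{proof}

\end{document}
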